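# A size characterization of $L^p$-improving measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stein asked for a characterization, in terms of size, of the positive measures that convolve $L^p$ into $L^q$ for some $q>p$. We give one on every compact metrizable abelian group, and for compactly supported measures on $\mathbb R^d$. A measure is $L^p$-improving if and only if it satisfies a Frostman condition on sets of small doubling. The exponent is independent of the group. In groups of bounded exponent it suffices to test cosets, which gives a dimension-free form of the theorems of Ritter and Wang for these groups. We also prove that every Ahlfors–David regular measure of positive exponent on the line is $L^p$-improving.

## 1. Introduction

Throughout, $G$ is a compact metrizable abelian group with Haar probability measure $m$, and $\mu$ is a Borel probability measure on $G$. One calls $\mu$ *$L^p$-improving* if $f\mapsto\mu*f$ is bounded from $L^p$ to $L^2$ for some $p<2$. By interpolation, it then improves every $L^p$ with $1<p<\infty$.

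### Previous results

In 1976 Stein [St] asked for a characterization of these measures in terms of their size. Polynomial Fourier decay is sufficient but not necessary. The property is known for Riesz products (Bonami [Bo], Ritter [Ri2]), for Cantor–Lebesgue measures (Oberlin [Ob], Beckner–Janson–Jerison [BJJ], Christ [Ch]), and under the criteria of Dooley, Hare and Roginskaya [DHR]. Graham, Hare and Ritter [GHR] found necessary conditions. Hare [Ha] gave an equivalent condition in terms of the $\Lambda(q)$ constants of the level sets of $\hat\mu$. That condition is itself a family of $L^2$–$L^q$ inequalities.

On a finite group, Ritter [Ri1] showed that $\mu$ gives a contraction $L^p\to L^2$ for some $p<2$ exactly when the quotients of elements of its support generate the group. Wang [Wa] extended this to finite quantum groups, where the criterion is that every nontrivial Fourier coefficient has norm less than one. He also showed that this criterion fails on the circle. In both theorems $p$ depends on the group.

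I know of no earlier size condition that is necessary and sufficient on an infinite group.

### New results

For a compact set $A$ with $m(A)>0$, put $\sigma(A)=m(A-A)/m(A)$.

**Theorem A.** *The measure $\mu$ is $L^p$-improving if and only if there are $C\ge1$ and $0<\delta\le1$ such that*
$$\mu(A)\le C\,\sigma(A)\,m(A)^\delta\qquad\text{for all compact $A$ with }m(A)>0.\tag{F}$$
*Moreover, (F) implies $\|\mu*f\|_{p'}\le3\|f\|_p$, where $1/p+1/p'=1$ and $p\in(1,2)$ depends only on $C$ and $\delta$.*

Necessity is immediate. We have $\mu*1_{A-A}\ge\mu(A)$ on $A$. So an $L^p\to L^2$ bound gives $\mu(A)m(A)^{1/2}\le Cm(A-A)^{1/p}$, and (F) holds with $\delta=1/p-1/2$.

On the circle, intervals are not enough as test sets. Let $A_k=\{x:\|2^{k^3}x\|_{\mathbb R/\mathbb Z}\le2^{-k^2}\}$ and $\mu=\sum_{k\ge1}2^{-k}m|_{A_k}/m(A_k)$. Then $\mu(I)\le C_s|I|^s$ for all intervals $I$ and all $s<1$. But (F) fails, because $\sigma(A_k)\le2$.

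**Corollary B.** *Suppose that $G$ has finite exponent $r$. Then $\mu$ is $L^p$-improving if and only if, for some $C,\delta>0$,*
$$\mu(x+H)\le C\,m(H)^\delta\qquad\text{for all $x$ and all open subgroups }H.\tag{1.1}$$
*In that case $\|\mu*f\|_{p'}\le3\|f\|_p$ with $p=p(r,C,\delta)<2$. Convolution by $\mu$ is a contraction $L^p\to L^2$ for some $p<2$ if and only if (1.1) holds with $C=1$ and some $\delta>0$. One can then take $p=p(r,\delta)$.*

For example, consider any Cayley graph on $\mathbb F_2^n$. Suppose a random step stays in each subspace $H$ with probability at most $Cm(H)^\delta$. Then a step from a random point of any set $A$ stays in $A$ with probability at most $3m(A)^{\delta'}$, where $\delta'>0$ depends only on $C$ and $\delta$.

The next corollary identifies what must be added to the Ritter–Wang criterion on infinite abelian groups.

**Corollary C.** *Convolution by $\mu$ is a contraction $L^p(G)\to L^2(G)$ for some $p<2$ if and only if (F) holds and $|\hat\mu(\chi)|<1$ for every nontrivial character $\chi$.*

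**Corollary D.** *A compactly supported probability measure on $\mathbb R^d$ is $L^p$-improving if and only if it satisfies (F) with Lebesgue measure in place of $m$.*

Rossi and Shmerkin [RS] record as open whether all Ahlfors–David regular measures of positive exponent on the line are $L^p$-improving. We answer this by a separate argument.

**Theorem E.** *Let $\nu$ be a probability measure on $\mathbb R$. Suppose there are $N,\beta>1$ and $r_0>0$ such that $\nu(B(x,Nr))\ge\beta\,\nu(B(x,r))$ for all $x$ and all $0<r\le r_0$. Then $\nu$ is $L^p$-improving. In particular, this holds for every Ahlfors–David regular probability measure of positive exponent.*

The proof of Theorem A gives no explicit value of $p(C,\delta)$, and it uses commutativity.

### Method

We condition a random variable on its difference with an independent copy. This doubles its entropy deficit, up to a loss. Sections 3 and 4 show that the loss more than doubles at the next step, unless a set of small doubling appears. Section 6 shows that, under (F), both alternatives are impossible for a near-extremizer of a suitable functional.

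The operations $\pm$ below are Arıkan's polarization transforms [Ar]. Their four-copy identity is the fibring identity of Gowers, Green, Manners and Tao [GGMT1]. Lemma 5.1 adapts an argument of Green, Manners and Tao [GMT]. Section 3 uses dependent random choice and is close in spirit to Katz–Koester [KK]. Doubling an extremizer is a method used by Geng and Nair [GN], and the final passage to norms is the duality of [CC]. Cohen and Zakharov [CZ] prove a related structure theorem for sets of moderate doubling in $\mathbb F_2^n$. The proof of Theorem A requires only standard facts about relative entropy.

## 2. Entropy deficit

Random variables take values in standard Borel spaces, and $\mathcal L$ denotes a law. For a $G^k$-valued $X$, define its *deficit* by
$$D(X|W)=\mathbb E\,\mathrm{KL}(\mathcal L(X|W)\,\|\,m^k)\ge0 .$$
This is unchanged if we apply an element of $GL_k(\mathbb Z)$ to $X$ or add a function of $W$ to $X$. The chain rules are
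$$D(X,Y|W)=D(X|W)+D(Y|X,W),\qquad D(X|V,W)=D(X|W)+I(X;V|W).$$
Thus the deficit is superadditive and increases under conditioning. Also
$$D(X\pm Y|W)\le D(X|W)+I(X;Y|W).\tag{2.1}$$
The *total correlation* of $X_1,\dots,X_k$ given $W$ is $D(X_1,\dots,X_k|W)-\sum_jD(X_j|W)$. It bounds the conditional mutual information between any two disjoint subfamilies.

Let $D(X|W)<\infty$, and let $N$ be $G$-valued and independent of $(X,W)$. Put
$$i(N\to X|W)=I(N;X+N|W)=D(X|W)-D(X+N|W),$$
$$\Psi_N(X|W)=i(N\to X|W)+i(-N\to X|W).$$
In these expressions $N$ is always taken independent of all the other variables. Note that $\Psi_N(-X|W)=\Psi_N(X|W)$.

**Lemma 2.1.** *Assume that the deficits involved are finite.*

(a) $\Psi_N(X|V,W)\le\Psi_N(X|W)+2I(X;V|W)$.

(b) *For independent $X,Y,N,N'$ we have $i(N\to X+Y)\le i(N\to X)$ and $i(N+N'\to X)\le i(N\to X)+i(N'\to X)$.*

(c) *Let $\mathbf X=(X_1,\dots,X_k)$ have total correlation $\tau$ given $W$, and let $A,M$ be functions of $\mathbf X$. Suppose that adding any $u\in G$ to all $X_j$ with $j\in J$ changes $A$ to $A+u$ and fixes $M$. Then*
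$$\Psi_N(A|M,W)\le\sum_{j\in J}\Psi_N(X_j|W)+2\tau .$$

*Proof.* For (a), conditioning on $V$ raises $D(X|W)$ by $I(X;V|W)$ and does not lower $D(X\pm N|W)$. The first inequality in (b) is data processing, and the second follows by adding $N$ and $N'$ in turn. For (c), data processing and superadditivity give
$$i(N\to A|M,W)\le D(\mathbf X|W)-D(\mathbf X+N1_J|W)\le\tau+\sum_{j\in J}i(N\to X_j|W).$$
Add the same inequality for $-N$. ∎

**Lemma 2.2.** *Let $U_1,\dots,U_k$ be conditionally independent copies of $U$ given $(V,W)$, and let $\Delta=(U_j-U_1)_{2\le j\le k}$. Then*
$$kD(U-V|W)\le D(\Delta|V,W)+D(V|W)+kI(U;V|W).$$

*Proof.* The left side is at most
$$D((U_j-V)_{j\le k}|W)=D(\Delta|W)+D(U_1-V|\Delta,W)\le D(\Delta|V,W)+D(V|U_1,\dots,U_k,W).$$
Conditional independence gives $I(V;U_1,\dots,U_k|W)\le kI(U;V|W)$. ∎

### Measuring structure

If $D(B)<\infty$, put $d(B)=D(B)-D(B-B')$, where $B'$ is an independent copy of $B$. This is the entropic analogue of $\log\sigma$. Fix $K\ge1$, to be chosen in Section 6, and define
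$$\Phi(N)=\sup_{D(B)<\infty}\big[D(B)-Kd(B)-K\Psi_N(B)\big].\tag{2.2}$$
Informally, $\Phi(N)$ is large when $N$ lies in a few translates of a small set of small doubling. Taking $B$ uniform shows that $\Phi\ge0$. Since $D(B)-\Psi_N(B)\le D(B+N)$, we also have $\Phi(N)\le D(N)$.

The supremum can be restricted to a fixed countable family $\mathcal B$ of continuous densities containing $1$. To see this, convolve $B$ with a continuous approximate identity. Each of $D(B)$, $D(B-B')$ and $D(B\pm N)$ is recovered in the limit, by (2.1) and lower semicontinuity. Then approximate continuous densities uniformly.

It follows that $\Phi$ is a lower semicontinuous, convex, translation invariant function of $\mathcal L(N)$. Put $\Phi(X|W)=\mathbb E\,\Phi(\mathcal L(X|W))$. This increases under conditioning and is unchanged by adding a function of $W$ to $X$.

We shall work with sequences of groups and random variables, suppressing the index. The constant $K$ stays fixed, and $o(\cdot)$ and $O(\cdot)$ refer to the sequence.

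## 3. Nearly independent pairs

**Proposition 3.1.** *For every $\theta>0$ there is $C_\theta$, depending only on $\theta$ and $K$, such that whenever $D(U,V|W)<\infty$,*
$$D(U-V|W)\le\tfrac\theta2\big[D(U|W)+D(V|W)\big]+C_\theta\,\mathrm{Err},$$
*where $N$ is arbitrary and $\mathrm{Err}=I(U;V|W)+\Psi_N(U|W)+\Psi_N(V|W)+\Phi(N)$.*

*Proof.* Consider sequences $(G,N,U,V,W)$ for which $t=\frac12[D(U|W)+D(V|W)]>0$ and $\mathrm{Err}=o(t)$. Let $\rho$ be the supremum of all limit points of $D(U-V|W)/t$, with $\rho=0$ if there are no such sequences. By (2.1), $D(U-V|W)\le t+\mathrm{Err}$, so $\rho\le1$. The same bound shows that counterexamples with $C_\theta\to\infty$ would form such a sequence and give $\rho\ge\theta$. It therefore suffices to prove that $\rho=0$.

Suppose that $\rho>0$. By a diagonal argument, choose such a sequence with $D(U-V|W)=\rho t+o(t)$. Any other sequence $(\tilde U,\tilde V,\tilde W)$ with deficits $O(t)$ and error $o(t)$ satisfies
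$$D(\tilde U-\tilde V|\tilde W)\le\tfrac\rho2\big[D(\tilde U|\tilde W)+D(\tilde V|\tilde W)\big]+o(t).\tag{3.1}$$
Indeed, along subsequences where the deficits are $o(t)$ this follows from (2.1). Along subsequences where their sum is comparable to $t$, it is the definition of $\rho$.

*Step 1: four variables, all of whose pairs are extremal.* Take conditionally independent copies $U_1,\dots,U_4$ of $U$ given $(V,W)$. Then take conditionally independent copies $V_1,\dots,V_4$ of $V$ given $(U_1,\dots,U_4,W)$. Each $(U_j,V_k,W)$ has the law of $(U,V,W)$. Writing $I=I(U;V|W)$, we have
$$D(U_1,\dots,U_4|W)\le4D(U|W)+4I,$$
$$D(V_1,\dots,V_4|U_1,\dots,U_4,W)\le4D(V|W)+16I.$$
So these eight variables have total correlation $o(t)$ given $W$.

Put $T_j=U_j-V_j$, $W'=(W,T_1,\dots,T_4)$ and $s=(2-\rho)t$. The chain rule gives
$$D(U_1,\dots,U_4|W')=8t-D(T_1,\dots,T_4|W)+o(t)\le4s+o(t),$$
$$D(U_j|W')\ge D(U_j|T_j,W)=s+o(t).$$
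Hence, given $W'$, each $U_j$ has deficit $s+o(t)$, and their total correlation is $o(t)$. Shifting all eight variables in Lemma 2.1(c) gives $\Psi_N(U_j|W')=o(t)$. Shifting only $U_j$ gives $\Psi_N(T_j|W)=o(t)$.

Let $j\ne k$. Applying (3.1) to $(T_j,-T_k,W)$ gives $D(T_j+T_k|W)\le\rho^2t+o(t)$. Therefore
$$\begin{aligned}D(U_j-U_k|W')&=D(U_j-V_k|W')\ge D(U_j-V_k|T_j+T_k,W)\\&=D(U_j-V_k,\,U_k-V_j|W)-D(T_j+T_k|W)\ge\rho s+o(t).\end{aligned}$$
By (3.1), $D(U_j-U_k|W')=\rho s+o(t)$.

*Step 2: $\rho=1$.* In this step every quantity is also conditioned on $W'$. Put
$$A=U_1-U_2,\qquad A'=U_1-U_3,\qquad S=U_1-U_2-U_3+U_4 .$$
The pair $(A,U_3-U_4)$ has error $o(t)$, by Step 1 and Lemma 2.1(c). So $D(S)\le\rho^2s+o(t)$, and
$$D(A|S)=D(A,U_3-U_4)-D(S)\ge\rho(2-\rho)s+o(t).\tag{3.2}$$

The variable $M=(U_1-U_3,U_2-U_4)$ carries the same information as $(A',S)$. We have
$$D(U_1,U_2|M)=D(U_1,\dots,U_4)-D(M)\le2(2-\rho)s+o(t),$$
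$$D(U_1|M)\ge D(U_1|U_1-U_3)=(2-\rho)s+o(t),$$
and the same lower bound for $D(U_2|M)$. Thus $I(U_1;U_2|M)=o(t)$. Shifting all four variables gives $\Psi_N(U_j|M)=o(t)$. Now (3.1) yields
$$D(A|A',S)=D(U_1-U_2|M)\le\rho(2-\rho)s+o(t).$$

Comparing with (3.2), we find $I(A;A'|S)=o(t)$ and $D(A|S)=\rho(2-\rho)s+o(t)$. Interchanging the indices $2$ and $3$ gives the same value for $D(A'|S)$. Lemma 2.1(c), with $J=\{1,3\}$ and $J=\{1,2\}$, gives $\Psi_N(A|S)+\Psi_N(A'|S)=o(t)$. Since $A-A'=U_3-U_2$, a last use of (3.1) gives
$$\rho s+o(t)=D(A-A')\le D(A-A'|S)\le\rho^2(2-\rho)s+o(t).$$
Thus $\rho(1-\rho)^2\le0$, and $\rho=1$.

*Step 3: contradiction.* By (2.1), both $D(U|W)$ and $D(V|W)$ now equal $t+o(t)$. So does $D(U|V,W)$. Lemma 2.2 with $k=2$ gives $D(U_1-U_2|V,W)\ge t+o(t)$. Lemma 2.1(a) gives $\Psi_N(U|V,W)=o(t)$.

Take $B$ with law $\mathcal L(U|V,W)$ in (2.2), and average over $(V,W)$. The averages of $D(B)$, $d(B)$ and $\Psi_N(B)$ are $t+o(t)$, $o(t)$ and $o(t)$. Hence $\Phi(N)\ge t+o(t)$, which contradicts $\mathrm{Err}=o(t)$. ∎

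## 4. Growth or structure

A *source* is a triple $\mathsf X=(X,W,R)$ with $X$ valued in $G$ and $D(X|W,R)<\infty$. Write $D(\mathsf X)=D(X|W,R)$ and $\Phi(\mathsf X)=\Phi(X|W,R)$.

*Copies* $(X_j,W_j)$ of a source always share $R$ and are conditionally independent given $R$. Define
$$\mathsf X^-=(X_1-X_2,(W_1,W_2),R),\qquad\mathsf X^+=(X_1,(W_1,W_2,X_1-X_2),R),$$
$$\overline{\mathsf X}=(X,\varnothing,(W,R)).$$
For a word $\omega$ in $+$ and $-$, the source $\mathsf X^\omega$ is obtained by applying the operations from left to right. By (2.1) and the chain rule,
$$D(\mathsf X^-)\le D(\mathsf X),\qquad D(\mathsf X^+)+D(\mathsf X^-)=2D(\mathsf X).\tag{4.1}$$

Take four copies, and put
$$U=X_1-X_2,\quad V=X_1-X_3,\quad W_*=(X_1-X_2-X_3+X_4,\,W_1,\dots,W_4,R).\tag{4.2}$$
Then $D(\mathsf X^{-+})=D(U|W_*)=D(V|W_*)$ and $D(\mathsf X^{+-})=D(U|V,W_*)$. Hence
$$D(\mathsf X^{+-})-D(\mathsf X^{-+})=I(U;V|W_*)\ge0.\tag{4.3}$$

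Write $(X',W',R)\preceq(X,W,R)$ if the two sources can be realized together so that $X'-X$ and $W'$ are functions of $(W,E,R)$, for some $E$ conditionally independent of $(X,W)$ given $R$. This relation is transitive and has three further properties.

- $\mathsf X^-\preceq\mathsf X$: take $E=(X_2,W_2)$.
- If $\mathsf X'\preceq\mathsf X$, then $\mathsf X'^+\preceq\mathsf X^+$: take two copies of $E$.
- If $\mathsf X'\preceq\mathsf X$, then $\Phi(\mathsf X')\le\Phi(X'|W,E,R)=\Phi(\mathsf X)$.

Call a sequence of sources *unstructured at scale $t$* if $\Phi(\mathsf X^{+^k})=o(t)$ for every fixed $k\ge0$. By the properties above, this condition passes to every $\mathsf X'\preceq\mathsf X$, and to $\mathsf X^\omega$ for every fixed $\omega$.

**Proposition 4.1.** *If $\mathsf A$ is unstructured at scale $t$ and $D(\mathsf A)=O(t)$, then $D(\mathsf A^-)=o(t)$.*

*Proof.* Suppose not. Pass to a subsequence on which $D(\mathsf A^\omega)/t\to a_\omega$ for every $\omega$, with $a_->0$. Put
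$$\theta=\sup_{a_\omega>0}a_{\omega-}/a_\omega\in(0,1],\qquad g_\omega=\theta a_\omega-a_{\omega-}\ge0 .$$
By (4.1) and (4.3), $a_{\omega+-}+a_{\omega--}\ge2a_{\omega-}$. Thus $g_{\omega+}+g_{\omega-}\le2g_\omega$, and in particular $g_{\omega-}\le2g_\omega$.

Fix $k\ge2$ with $2^{4-k}C_{\theta/4}<\theta^2/4$. Choose $\omega$ with $a_\omega>0$ and $g_\omega\le(\theta/4)^{k+1}a_\omega$. The numbers $b_j=a_{\omega-^j}$ satisfy $b_{j+1}\ge\theta b_j-2^jg_\omega$. By induction,
$$b_{j+1}\ge\tfrac\theta2b_j>0\qquad(0\le j\le k).\tag{4.4}$$

Let $\mathsf B=\mathsf A^\omega$, with copies $(B_j,W_j)$ for $0\le j\le2^{k+1}$. Let $\mathcal W$ consist of the shared variable and all the $W_j$. Given $\mathcal W$, the $B_j$ are independent. The variable of $\mathsf B^{-^j}$ is a signed sum $\Sigma_j$ of $B_1,\dots,B_{2^j}$. Put
$$\psi_\pm=D(\Sigma_k|\mathcal W)-D(\Sigma_k\pm B_0|\mathcal W).$$
One obtains $\Sigma_k$ from $\Sigma_{k-1}$ by adding $2^{k-2}$ copies with each sign. By Lemma 2.1(b) and exchangeability of the copies, each addition with sign $\pm$ lowers the deficit by at least $\psi_\pm$. So
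$$\psi_++\psi_-\le2^{2-k}D(\Sigma_{k-1}|\mathcal W).$$

Write $\Sigma_{k+1}=\Sigma_k-\Sigma_k'$. For each value of $\mathcal W$, apply Proposition 3.1 to $(\Sigma_k,\Sigma_k')$ with $N=B_0$ and parameter $\theta/4$. Average, and use $\Phi(\mathsf B)=o(t)$. This gives
$$b_{k+1}\le\tfrac\theta4b_k+2^{3-k}C_{\theta/4}\,b_{k-1}<\tfrac\theta2b_k,$$
where we used $b_{k-1}\le2b_k/\theta$. This contradicts (4.4). ∎

The next statement places no bound on $D(\mathsf X)$ relative to $t$. This is what makes the final exponent independent of the group.

**Proposition 4.2.** *Let $t=D(\mathsf X^-)>0$. If $\mathsf X$ and $\overline{\mathsf X^+}$ are unstructured at scale $t$, then it is impossible that $D(\mathsf X^{+-})\le2t+o(t)$.*

*Proof.* Suppose that this bound holds. Proposition 4.1 applied to $\mathsf X^-$ gives $D(\mathsf X^{--})=o(t)$. So $D(\mathsf X^{-+})=2t+o(t)$. In the notation (4.2), identity (4.3) gives
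$$D(V|W_*)=2t+o(t),\qquad I(U;V|W_*)=o(t).$$

Let $\mathsf A=\overline{\mathsf X^{+-}}$. Thus $\mathsf A=(X_1-X_2,\varnothing,R')$, where $R'$ is equivalent to $(V,W_*)$, and hence to $(X_1-X_3,X_2-X_4,W_1,\dots,W_4,R)$. Given $R'$, the variables $X_1$ and $X_2$ are independent, so $\mathsf A\preceq(X_1,\varnothing,R')$. Moreover
$$\mathcal L(X_1|R')=\mathcal L(X_1|X_1-X_3,W_1,W_3,R).$$
So $(X_1,\varnothing,R')$ and $\overline{\mathsf X^+}$ have the same value of $\Phi$ after any number of $+$ operations. Therefore $\mathsf A$ is unstructured at scale $t$.

Both $\mathsf A$ and $\mathsf A^+$ have deficit $O(t)$, so Proposition 4.1 applies to each. Take four conditionally independent copies of $U$ given $(V,W_*)$, and let $\Delta$ be their differences, as in Lemma 2.2. Then
$$D(\Delta|V,W_*)=4D(\mathsf A)-D(\mathsf A^{++})=2D(\mathsf A^-)+D(\mathsf A^{+-})=o(t).$$
Since $U-V=X_3-X_2$, we have $D(U-V|W_*)\ge t$. Lemma 2.2 with $k=4$ now gives $4t\le2t+o(t)$, a contradiction. ∎

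## 5. The entropic form of (F)

Write $D_\mu(Z|W)=\mathbb E\,\mathrm{KL}(\mathcal L(Z|W)\|\mu)$.

**Lemma 5.1.** *Assume (F), and put $L=(12+\log C)/\delta$. If $B,Z$ are independent and $D(B)<\infty$, then*
$$D(B)\le L\big[d(B)+i(Z\to B)+D_\mu(Z)+1\big].$$

*Proof.* Put $h=D(B)$, $u=d(B)+i(Z\to B)$ and $\kappa=D_\mu(Z)$. We may assume $\kappa<\infty$. Let $N=Z-B'$, where $B'$ is a further independent copy of $B$. Then $D(N)\le h$, and $i(N\to B)\le u$ by Lemma 2.1(b).

Put $Q=\mathcal L(B+N)$ and
$$E=\{y:\mathrm{KL}(\mathcal L(B+y)\|Q)\le2u\}.$$
This set is compact, by lower semicontinuity. The average of the divergence over $y\sim N$ is $i(N\to B)$. Hence $a=\mathbb P(N\in E)\ge\frac12$.

Let $\chi=1_E(N)$, and let $h_j$ be the deficit of $N$ conditioned on $\chi=j$, with $h_0=0$ if $a=1$. We have
$$ah_1+(1-a)h_0=D(N|\chi)\le h+\log2,$$
$$h-u\le D(N+B|\chi)\le ah+(1-a)h_0.$$
Combining these gives
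$$\log\frac1{m(E)}\le h_1\le h+2u+2\log2.\tag{5.1}$$

Let $\check Q$ be the reflection of $Q$. For $y\in E-E$, data processing gives $\mathrm{KL}(\mathcal L(B-B'+y)\|Q*\check Q)\le4u$. Mutual information is at most the average divergence from any fixed law. So if $T$ is uniform on $E-E$, then $i(T\to B-B')\le4u$. Hence
$$\log\frac1{m(E-E)}=D(T)\ge D(T+B-B')\ge h-5u.\tag{5.2}$$
By (5.1) and (5.2), $\sigma(E)\le4e^{7u}$ and $m(E)\le e^{5u-h}$.

Some translate $A$ of $E$ has $\mathbb P(Z\in A)\ge\frac12$. Data processing gives $\kappa\ge\frac12\log(1/\mu(A))-\log2$, that is, $\mu(A)\ge\frac14e^{-2\kappa}$. Applying (F) to $A$ yields $\delta h\le12u+2\kappa+\log(16C)$. ∎

## 6. Proof of Theorem A

Assume (F), and set $K=2L+1$.

### States and their cost

A *state* is a quadruple $P=(X,Z,W,R)$ with $X,Z$ valued in $G$. Put $Y=X+Z$. The *source* and the *cost* of $P$ are
$$\mathsf X_P=(X,W,(Z,R)),\qquad c(P)=I(X;Z|W,R)+I(Y;Z|W,R)+D_\mu(Z|W,R).$$
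We require $D(\mathsf X_P)$ and $c(P)$ to be finite. Write
$$D(P)=D(\mathsf X_P),\qquad\Phi(P)=\Phi(\mathsf X_P),\qquad\ell(P)=D(\mathsf X_P^-).$$

Take two copies of $(X,W)$, conditionally independent given $(Z,R)$. Put $Y_j=X_j+Z$ and $\Delta=X_1-X_2=Y_1-Y_2$. Define
$$P^+=(X_1,Z,(W_1,W_2,\Delta),R),\qquad\overline P=(X,Z,\varnothing,(W,R)).$$
Their sources are $\mathsf X_P^+$ and $\overline{\mathsf X_P}$. Passing to $\overline P$ does not change $D$, $\Phi$ or $c$.

In the next two displays every term is also conditioned on $R$. By the chain rule,
$$c(P)=I(X,W;Z)+I(Y,W;Z)-I(W;Z)+D_\mu(Z).$$
For conditionally independent copies $T_1,T_2$ of any $T$ given $Z$, we have $I(T_1,T_2;Z)=2I(T;Z)-I(T_1;T_2)$. Hence the *saving* $s(P)=2c(P)-c(P^+)$ is
$$\begin{aligned}s(P)={}&I(X_1,W_1;X_2,W_2)+I(Y_1,W_1;Y_2,W_2)-I(W_1;W_2)\\&+I(\Delta;Z|W_1,W_2)+D_\mu(Z)\ \ge0.\end{aligned}\tag{6.1}$$
In particular $P^+$ is a state. The next lemma says that structure forces a saving.

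**Lemma 6.1.** $\Phi(P)\le L\big(3s(\overline P)+1\big)$.

*Proof.* Both sides are averages over $(W,R)$, so we may assume that these variables are absent. Then
$$s(P)=I(X_1;X_2)+I(Y_1;Y_2)+I(\Delta;Z)+D_\mu(Z).$$
Let $X_z$ have law $\mathcal L(X|Z=z)$. Let $z\mapsto B_z\in\mathcal B$ be Borel with finitely many values. Denote by $h$, $d$ and $\psi$ the averages of $D(B_z)$, $d(B_z)$ and $\Psi_{X_z}(B_z)$ over $z\sim Z$. By monotone convergence, it suffices to prove
$$h-Kd-K\psi\le L(3s(P)+1).\tag{6.2}$$

Given $(X_1,X_2,Z)$, draw $Z'$ from $\mathcal L(Z|\Delta)$. Then $(\Delta,Z')$ has the law of $(\Delta,Z)$, and
$$I(X_1,X_2,Z;Z')=I(\Delta;Z).\tag{6.3}$$
Given all these variables, draw $B,B'$ independently with the law of $B_{Z'}$. For a $G$-valued function $T$ of $(X_1,X_2,Z)$, put
$$j(T)=I(T;T+B|Z')=h-D(T+B|Z').$$

Given $Z'=z$, the variable $\Delta$ is distributed as the difference of two independent copies of $X_z$. So $j(\Delta)\le\psi$ by Lemma 2.1(b). Next,
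$$\begin{aligned}j(X_1)&\le I(X_1;X_2|Z')+I(X_1;X_1+B|X_2,Z')\\&=I(X_1;X_2|Z')+h-D(\Delta+B|X_2,Z')\\&\le I(X_1;X_2)+I(\Delta;Z)+\psi,\end{aligned}$$
where the last line uses (6.3). The same bound holds with $Y_1,Y_2$ in place of $X_1,X_2$.

Since $Z=Y_1-X_1$, data processing and superadditivity give
$$I(Z;Z+B-B'|Z')\le2h-D(Y_1+B,X_1+B'|Z')\le j(Y_1)+j(X_1).$$
By (6.3), $D_\mu(Z|Z')\le D_\mu(Z)+I(\Delta;Z)$. By Lemma 2.1(b), $d(B_z-B_z')\le2d(B_z)$.

Apply Lemma 5.1 to $B-B'$ and $Z$, conditionally on $Z'$, and average. We obtain
$$h-d\le L\big[2d+2\psi+I(X_1;X_2)+I(Y_1;Y_2)+3I(\Delta;Z)+D_\mu(Z)+1\big].$$
This implies (6.2). ∎

### The extremal argument

Condition (F) is preserved under convolution with a probability measure. We may therefore assume that $\mu$ has a bounded density, provided the final bound depends only on $C$ and $\delta$. The general case then follows by using an approximate identity.

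For $0<\lambda\le\frac12$, put
$$F(P)=\lambda^2D(P)-c(P),\qquad F^*=\sup_P\big[F(P)+\lambda\ell(P)\big].$$
This supremum is finite. Indeed, conditionally on $(W,R)$,
$$D(Z)+D(X|Z)=D(X,Y)\ge D(X)+D(Y)=2D(X|Z)-I(X;Z)-I(Y;Z).$$
Thus $\ell(P)\le D(P)\le c(P)+\log\|d\mu/dm\|_\infty$.

**Claim.** *There is $\lambda=\lambda(C,\delta)$ for which $F^*\le1$ for all such $G$ and $\mu$.*

Otherwise there is a sequence $(G,\mu,\lambda)$ with $\lambda\to0$ and $F^*>1$. By (4.1), every state $Q$ satisfies
$$F(Q^+)=2F(Q)-\lambda^2\ell(Q)+s(Q).\tag{6.4}$$
Put $\Gamma(Q)=F^*-F(Q)$. Then $\Gamma(Q)\ge\lambda\ell(Q)\ge0$, and (6.4) gives
$$\Gamma(Q^+)+s(Q)\le2\Gamma(Q)+\lambda^2\ell(Q)\le3\Gamma(Q).$$
Both terms on the left are nonnegative. Together with Lemma 6.1, this gives
$$\Gamma(Q^+)\le3\Gamma(Q),\qquad\Gamma(\overline Q)=\Gamma(Q),\qquad\Phi(Q)\le L(9\Gamma(Q)+1).\tag{6.5}$$

Choose $P$ with $F(P)+\lambda\ell(P)\ge\frac34F^*$, and put $t=\ell(P)$. From $F^*\ge F(P^+)+\lambda\ell(P^+)$ and (6.4), we get
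$$\tfrac12F^*+\lambda\ell(P^+)\le(2\lambda+\lambda^2)t.$$
It follows that $1<F^*\le6\lambda t$. Therefore
$$t\to\infty,\qquad\Gamma(P)\le\tfrac14F^*+\lambda t=o(t),\qquad\ell(P^+)\le(2+\lambda)t.$$
By (6.5), both $\mathsf X_P$ and $\overline{\mathsf X_P^+}$ are unstructured at scale $t$. But $D(\mathsf X_P^-)=t$ and $D(\mathsf X_P^{+-})=\ell(P^+)\le2t+o(t)$. This contradicts Proposition 4.2 and proves the claim.

### From entropy to norms

Take $\lambda$ from the claim and put $p=2-\lambda^2$. Let $f,g$ be continuous and strictly positive, and put $J=\int g\,(\mu*f)\,dm$. Let $(X,Z)$ have law
$$J^{-1}f(x)g(x+z)\,dm(x)\,d\mu(z).$$
This defines a state $P$ with $W,R$ absent. Its divergence from $m\otimes\mu$ is
$$H=D(X|Z)+D_\mu(Z)=\mathbb E\log f(X)+\mathbb E\log g(Y)-\log J.$$
The inequality $F(P)\le1$ reads
$$D(X)+D(Y)\le pD(X|Z)+D_\mu(Z)+1\le pH+1.$$
By Jensen's inequality,
$$\begin{aligned}p\log J&\le\big[\mathbb E\log f(X)^p-D(X)\big]+\big[\mathbb E\log g(Y)^p-D(Y)\big]+1\\&\le\log\|f\|_p^p+\log\|g\|_p^p+1.\end{aligned}$$
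So $J\le3\|f\|_p\|g\|_p$. Positivity, density and duality give $\|\mu*f\|_{p'}\le3\|f\|_p$ for all $f$. This proves Theorem A. ∎

## 7. Proofs of the corollaries

We first record the argument of [Wa] that removes the constant.

**Lemma 7.1.** *Suppose that convolution by $\mu$ has norm at most $3$ from $L^{p_0}$ to $L^2$, where $p_0<2$. Suppose also that $|\hat\mu(\chi)|\le\rho<1$ for all nontrivial $\chi$. Then it is a contraction $L^p\to L^2$ for some $p=p(p_0,\rho)<2$.*

*Proof.* Convolution by $\mu-m$ has norm at most $\rho$ on $L^2$, and at most $4$ from $L^{p_0}$ to $L^2$. By interpolation, its $L^p\to L^2$ norm is at most $\sqrt{p-1}$ when $p$ is close to $2$. With $a=\int f\,dm$,
$$\|\mu*f\|_2^2\le|a|^2+(p-1)\|f-a\|_p^2\le\|f\|_p^2.$$
The last inequality is [RX, Theorem 1]. ∎

**Corollary B.** Testing on $1_H$ proves both necessity statements.

For sufficiency, note that every trigonometric polynomial on $G$ factors through a finite quotient, and that (1.1) passes to quotients. So we may assume that $G$ is finite. We use the polynomial Freiman–Ruzsa theorem [GGMT2, Theorem 1.1]: in an abelian group of exponent $r$, a finite set with $|A+A|\le M|A|$ is covered by $(2M)^{O(r^3)}$ cosets of a subgroup of size at most $|A|$.

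Plünnecke's inequality gives $|A+A|\le\sigma(A)^2|A|$. Hence $\mu(A)\le C(2\sigma(A))^bm(A)^\delta$ for some $b=b(r)\ge1$. Since $\mu(A)\le\mu(A)^{1/b}$, condition (F) follows, and Theorem A applies.

Now suppose $C=1$. Each level set of a nontrivial character $\chi$ has $\mu$-measure at most $2^{-\delta}$. So
$$|\hat\mu(\chi)|^2\le1-(1-2^{-\delta})(1-\cos(2\pi/r)),$$
and Lemma 7.1 applies. ∎

**Corollary C.** For necessity of the Fourier condition, expand the inequality for $1+\varepsilon\,\mathrm{Re}\,\chi$ to second order. This gives $|\hat\mu(\chi)|^2\le p-1$.

For sufficiency, Theorem A shows that $\mu$ maps $L^2$ into some $L^q$ with $q>2$. On a probability space, a positive power-bounded operator on $L^2$ with this property has essential spectral radius less than one (Glück [Gl], extending a theorem of Miclo). So there is $\rho<1$ such that $|\hat\mu(\chi)|>\rho$ for only finitely many $\chi$. Hence $\sup_{\chi\ne1}|\hat\mu(\chi)|<1$, and Lemma 7.1 applies. ∎

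**Corollary D.** Necessity is proved as in Section 1. For sufficiency, rescale so that $\mu$ is supported in $[-\frac18,\frac18]^d$. A compact set $A\subset\mathbb T^d$ lifts to a compact set $\tilde A\subset[-\frac12,\frac12]^d$ with $|\tilde A|=m(A)$ and $|\tilde A-\tilde A|\le2^dm(A-A)$. So the image of $\mu$ on $\mathbb T^d$ satisfies (F).

Theorem A gives $\|\mu*f\|_2\le3\|f\|_p$ whenever $f$ is supported in a cube of side $\frac14$. Tile $\mathbb R^d$ by such cubes and sum, using bounded overlap and $\ell^p\subset\ell^2$. ∎

## 8. Proof of Theorem E

We combine a pointwise domination, in the manner of Dolgopyat [Do], with the fact that Littlewood–Paley constants tend to one as the exponent tends to two. Christ [Ch] used this fact for Cantor measures.

Ahlfors–David regular measures satisfy the hypothesis: if $B(x,r)$ meets the support, compare with balls centred at a point of the intersection. By iterating the hypothesis, enlarging $N$ and decreasing $r_0$, we may assume $\beta\ge20$. Put
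$$c=\tfrac12(1-\cos(1/N)),\qquad\varepsilon=\sqrt{c/2},\qquad R=1/r_0.$$

**Local cancellation.** Let $|\xi|\ge R$ and $w(y)=\frac{|\xi|}2e^{-|\xi y|}$. We claim that for every $u$,
$$\Big|\int e^{-i\xi y}w(y-u)\,d\nu(y)\Big|\le(1-c)\int w(y-u)\,d\nu(y).\tag{8.1}$$
Fix a phase $\alpha$, and let $y_k$ be the points with $\xi y_k+\alpha\in2\pi\mathbb Z$. The balls $B(y_k,1/|\xi|)$ are disjoint, and $w(\cdot-u)$ varies by a factor of at most $e^2$ on each. So the smaller balls $B(y_k,1/(N|\xi|))$ carry at most a fraction $e^2/20<\frac12$ of the measure $w(\cdot-u)\nu$. Outside them, $\cos(\xi y+\alpha)\le\cos(1/N)$. Since $\alpha$ is arbitrary, (8.1) follows.

**Domination.** Suppose $f\in L^2$ has Fourier support within distance $\varepsilon|\xi|$ of $\xi$, and write $f(x)=e^{i\xi x}g(x)$. Since $\hat w(\zeta)=\xi^2/(\xi^2+\zeta^2)$, we have $\|g-w*g\|_2\le\varepsilon^2\|f\|_2$. Split $g=w*g+(g-w*g)$ and apply (8.1) to the first term. This gives
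$$|\nu*f|\le\nu*h,\qquad h=(1-c)\,w*|g|+|g-w*g|,\qquad\|h\|_2\le(1-\tfrac c2)\|f\|_2.\tag{8.2}$$

**Summing the frequency pieces.** Partition $\{|\xi|\ge R\}$ into the intervals $I=\pm[R(1+\varepsilon)^k,R(1+\varepsilon)^{k+1})$, $k\ge0$, with Fourier projections $P_I$. By the Littlewood–Paley theorem, $(F_I)\mapsto\sum_IP_IF_I$ is bounded from $L^4(\ell^2)$ to $L^4$. It has norm one from $L^2(\ell^2)$ to $L^2$. By interpolation, we can choose $q>2$ so that its norm $a_q$ from $L^q(\ell^2)$ to $L^q$ satisfies $a_q(1-\frac c2)<1$.

Let $\phi$ be a smooth compactly supported probability density. Let $M<\infty$ be the $L^2\to L^q$ norm of convolution by $\phi*\nu$. By (8.2) and positivity,
$$\|\phi*\nu*P_If\|_q\le(1-\tfrac c2)M\|P_If\|_2 .$$
Use Bernstein's inequality for the frequencies in $(-R,R)$ and Minkowski's inequality for the rest. We get
$$\|\phi*\nu*f\|_q\le C_R\|f\|_2+a_q\Big(\sum_I\|\phi*\nu*P_If\|_q^2\Big)^{1/2}\le\big(C_R+a_q(1-\tfrac c2)M\big)\|f\|_2 .$$
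Thus $M$ is bounded independently of $\phi$. Letting $\phi$ run through an approximate identity shows that $\nu$ maps $L^2$ to $L^q$. By duality and reflection, it maps $L^{q'}$ to $L^2$. ∎
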